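\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bfG}{{\mathbf G}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\bdd}{\operatorname{Bdd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic actions of lattices in products]{Hyperbolic actions of lattices in products\\ come from a single factor}
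\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a product of locally compact second countable groups. We show that every action of general type of $\Gamma$ on a hyperbolic space comes, up to a bounded additive error, from a continuous action of the closure of one of its projections. The space need not be proper, and nothing further is assumed about the factors or the lattice. As applications we classify, up to rescaling and rough isometry, the coarsely minimal actions of irreducible higher-rank lattices over all local fields, of Burger--Mozes groups, and of simply connected simple groups over global fields.
\end{abstract}

\maketitle

\section{Introduction}

Can a lattice act on a hyperbolic space in a way that its ambient group does not account for? Haettel \cite{Haettel} proved that a lattice in a product of simple algebraic groups of rank $\geq 2$ has only elliptic and parabolic actions. Bader, Caprace, Furman and Sisto \cite[Theorem 1.1]{BCFS} then treated all irreducible lattices in higher-rank semisimple \emph{Lie} groups: each coarsely minimal action is equivariantly quasi-isometric to the action on the symmetric space of a rank-one factor. They expect the same to hold over other local fields and for boundary-transitive groups of tree automorphisms \cite[Remark 1.6]{BCFS}. In this paper we prove a superrigidity theorem for lattices in products of \emph{arbitrary} locally compact second countable groups, and derive classification results from it. We also replace quasi-isometries by maps that preserve distances up to an additive constant, which strengthens the conclusion already for Lie groups.

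\subsection{Generalities on hyperbolic actions}

Hyperbolic spaces are geodesic, but need not be proper or separable, and actions on them are isometric. We write \emph{lcsc} for locally compact second countable. Given an action on $X$ and a base point $o$, we set
\[
|g|_X=d(o,go),\qquad \ell_X(g)=\lim_{n\to\infty} |g^n|_X/n,
\]
and we call $g$ \emph{loxodromic} if $\ell_X(g)>0$. For real functions on a group, $f\approx f'$ means that $f-f'$ is bounded. The choice of $o$ does not affect $|\cdot|_X$ up to $\approx$.

An action without loxodromic elements has bounded orbits or a single limit point. An action with a loxodromic element is \emph{lineal} if it preserves a pair of points of $\partial X$, \emph{focal} if it fixes a point of $\partial X$ and is not lineal, and \emph{of general type} otherwise. The last case occurs exactly when there are two loxodromic elements with no common fixed point at infinity. See \cite[\S 8]{Gromov} and \cite[\S 3]{CCMT} for these facts.

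Following \cite{BCFS}, an action is \emph{coarsely minimal} if $X$ is unbounded, the limit set is not a single point, and all non-empty invariant quasi-convex subsets are coarsely dense. Such an action has a loxodromic element. Let $\bdd_C(Y)$ be the space of non-empty closed subsets of $Y$ of diameter at most $C$, with the Hausdorff metric. In \cite{BCFS}, actions on $X$ and $Y$ are called \emph{equivalent} if there is an equivariant quasi-isometry $X\to\bdd_C(Y)$ for some $C$. We call them \emph{roughly isometric} if this map can be chosen to change distances by a bounded amount, and \emph{roughly homothetic} if this holds after rescaling the metric of $Y$.

\subsection{Superrigidity of hyperbolic actions}

Our main result is the following.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a lattice in a product $G=G_1\times\dots\times G_N$ of lcsc groups, and let $H_i$ be the closure of $\pr_i(\Gamma)$ in $G_i$. Consider an action of $\Gamma$ on a hyperbolic space $X$, and assume that either
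\begin{itemize}
\item[(a)] the action is of general type, or
\item[(b)] the action is focal, $\Gamma$ is uniform and $G$ is compactly generated.
\end{itemize}
Then there is exactly one index $i$ for which $H_i$ has a continuous action on a hyperbolic space $Y$ satisfying
\[
|\gamma|_X\approx|\pr_i(\gamma)|_Y\qquad(\gamma\in\Gamma).
\]
If the action on $X$ is coarsely minimal, then $Y$ can be chosen so that this action is roughly isometric to
$\Gamma\xrightarrow{\pr_i}H_i\longrightarrow\Isom(Y)$.
\end{theorem}

Case (a) involves no hypothesis of irreducibility, cocompactness, integrability or compact generation. Lineal actions must be left out: the lattice $\bbZ[\sqrt2]<\bbR\times\bbR$ acts on the line by translations through the trace, and this action comes from neither factor.

Superrigidity for lattices in general products was known for more special targets. These include proper CAT($-1$) spaces and trees (Monod--Shalom \cite{MS}), hyperbolic graphs of bounded valency and proper cocompact hyperbolic spaces (Mineyev--Monod--Shalom \cite{MMS}), and CAT(0) spaces when the lattice is uniform or satisfies integrability conditions (Monod \cite{Monod}). For arbitrary hyperbolic spaces, the introduction of \cite{Haettel} reports an announcement by Bader and Furman that the action on a closed subset of $\partial X$ extends to one factor. Theorem~\ref{T:main} yields such an extension on the limit set, and it also extends the action on the space.

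To pass from superrigidity to a classification, we specify the factors. If $\bfG$ is a connected, almost $k$-simple, $k$-isotropic group over a local field $k$, we let $\bfG(k)^+$ be the image in $\bfG(k)$ of the $k$-points of its simply connected cover.

\begin{definition}\label{D:standard}
An lcsc group $H$ is \emph{standard of rank one} if it acts continuously and properly on a \emph{model space} $X_H$, which is either
\begin{itemize}
\item a rank-one symmetric space of non-compact type, where the image of $H$ contains $\Isom(X_H)^\circ$, or
\item a locally finite tree with all degrees $\ge3$, where $H$ is $2$-transitive on the ends.
\end{itemize}
It is \emph{standard of higher rank} if it is a closed subgroup of $\bfG(k)$ containing $\bfG(k)^+$, for some $\bfG$ and $k$ as above with $\rk_k\bfG\ge2$.
\end{definition}

The first class contains the standard rank-one groups of \cite{CCMT} and the almost simple algebraic groups of rank one over local fields. We say that an action of $\Gamma$ on $X$ is \emph{modelled on} an action on $Y$ if $|\gamma|_X\approx\lambda|\gamma|_Y$ for some $\lambda>0$. In that case $\ell_X=\lambda\ell_Y$.

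\begin{theorem}\label{T:standard}
Let $N\geq2$, and let $\Gamma$ be a lattice in a product $G_1\times\dots\times G_N$ of standard groups, with dense projection to each factor. Consider an action of $\Gamma$ on a hyperbolic space $X$. Assume that it is of general type, or that it has a loxodromic element and $\Gamma$ is uniform.

Then the action is modelled on $X_{G_i}$ for exactly one rank-one factor $G_i$. If it is coarsely minimal, then it is roughly homothetic to the action on $X_{G_i}$.
\end{theorem}

A lattice in $\prod_i\bfG_i(k_i)$ is called \emph{irreducible} if the closure of its projection to each proper sub-product contains the corresponding groups $\bfG_i(k_i)^+$. This is the usual notion, see \cite[Theorem II.6.7]{Margulis}.

\begin{corollary}\label{C:local}
For $1\le i\le N$, let $k_i$ be a local field of any characteristic and let $\bfG_i$ be a connected, almost $k_i$-simple, $k_i$-isotropic group. Assume that $\sum_i\rk_{k_i}\bfG_i\ge2$, and let $\Gamma<\prod_i\bfG_i(k_i)$ be an irreducible lattice.

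Then every action of $\Gamma$ on a hyperbolic space with a loxodromic element is modelled on the symmetric space or Bruhat--Tits tree of exactly one rank-one factor. Every coarsely minimal action is roughly homothetic to one of these.
\end{corollary}

Taking all $k_i=\bbR$ and weakening rough homothety to equivalence gives \cite[Theorem 1.1]{BCFS}. Actions on trees go back to Margulis \cite{Margulis-amalgam}, and actions of Chevalley groups over number rings were studied by Manning \cite{Manning}.

Since Theorem~\ref{T:main} allows any factors, it also applies to adelic groups and to commensurators.

\begin{theorem}\label{T:global}
Let $\bfG$ be a connected, simply connected, absolutely almost simple group over a global field $K$. Let $S$ be a finite or infinite set of places, containing the archimedean ones, with $\sum_{v\in S}\rk_{K_v}\bfG\ge2$. Let $\Gamma=\bfG(\calO_S)$; the case $\Gamma=\bfG(K)$ is allowed.

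Then every action of $\Gamma$ on a hyperbolic space with a loxodromic element is modelled on the symmetric space or Bruhat--Tits tree of $\bfG(K_v)$, for exactly one $v\in S$ with $\rk_{K_v}\bfG=1$. Every coarsely minimal action is roughly homothetic to one of these.
\end{theorem}

It is shown in \cite{OOR} that the actions of general type of $\SL_2$ over a countable field of characteristic zero are determined, up to a coarse equivalence, by their projectivized translation length functions. For number fields, Theorem~\ref{T:global} lists the functions that occur.

\begin{corollary}\label{C:comm}
Let $\Gamma$ be a lattice in an lcsc group $G$, and let $\Lambda<G$ be a countable dense subgroup which contains and commensurates $\Gamma$. Suppose that $\Lambda$ has an action of general type on a hyperbolic space $X$ in which $\Gamma$ has unbounded orbits. Then $G$ acts continuously on a hyperbolic space $Y$ with $|\cdot|_X\approx|\cdot|_Y$ on $\Lambda$.
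\end{corollary}

For proper CAT($-1$) targets, commensurator superrigidity is due to Burger and Mozes \cite{BM96}.

\subsection{Hyperbolic structures}

A \emph{hyperbolic structure} on a group is an equivalence class of cobounded actions on hyperbolic spaces \cite{ABO}. It is \emph{non-trivial} if the spaces are unbounded, in which case the actions are coarsely minimal. Actions coming from different factors are inequivalent by Claim~\ref{Cl:unique}. So for the groups of Corollary~\ref{C:local} and Theorem~\ref{T:global}, and for the uniform lattices of Theorem~\ref{T:standard}, the non-trivial structures are in bijection with the factors, or places, of rank one.

\begin{example}[An Ostrowski theorem]
The non-trivial hyperbolic structures of $\SL_2(\bbQ)$ are given by the hyperbolic plane and by one tree for each prime. For $m\ge2$, those of $\SL_2(\bbZ[1/m])$ are given by the plane and the trees of the primes dividing $m$. The group $\SL_2(\mathbb F_q[t,t^{-1}])$ has exactly two.
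\end{example}

\begin{example}[A single structure, at the prime $2$]
Let $\bfG$ be the spin group of $x_1^2+\dots+x_5^2$. This form has Witt index $0$ over $\bbR$, index $1$ over $\bbQ_2$, and index $2$ over $\bbQ_p$ for odd $p$. Thus $\bfG(\bbQ)$ has just one non-trivial hyperbolic structure.
\end{example}

\begin{example}[Non-linear lattices]
The finitely presented simple groups of Burger and Mozes \cite{BM00b} are uniform lattices with dense projections in products of two standard tree groups. Hence each has exactly two non-trivial hyperbolic structures. An infinite Kac--Moody group over a large finite field is a non-uniform lattice in the product of the automorphism groups of its two buildings \cite{Remy}. By Theorem~\ref{T:main}, one of its two standard Borel subgroups has bounded orbits in any action of general type.
\end{example}

\subsection{Outline of proofs}

We rely on the construction of boundary maps in \cite{BCFS}. Its input is an amenable $\Gamma$-space whose square is ergodic and \emph{coarsely metrically ergodic}. That property is proved in \cite{BCFS} for a group acting on its own Poisson boundary. It is transferred to lattices in Lie groups by discretizing Brownian motion, and this is what confines the result to Lie groups. In Section~\ref{S:cme} we prove it for any lattice acting on a Poisson boundary of the ambient group. We use the bilateral shift, as Kaimanovich \cite{Kaimanovich} does for double ergodicity. The new point is that an invariant metric gives a function on a finite measure space over $\Gamma\backslash G$, and the ergodic theorem for one level set of this function bounds the metric. No moment condition is needed.

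In Section~\ref{S:boundary} we deduce that $|\cdot|_X$ is bounded on the elements of $\Gamma$ whose $i$-th coordinate is small, for some $i$. This adapts \cite[\S\S 4.3, 4.5]{BCFS}, with a continuity argument in place of bounds on Radon--Nikodym derivatives.

In general there is no model space to compare $X$ with, so in Section~\ref{S:extension} we build one. We extend $|\cdot|_X$ to $H_i$, make it continuous by a convolution, and take a convex subset of the injective hull, using results of Lang \cite{Lang}. Section~\ref{S:class} determines the continuous actions of standard groups and derives the applications.

\begin{remark}
One part of the extension envisaged in \cite[Remark 1.6]{BCFS} is not settled here. For non-uniform lattices in products of standard groups, outside the algebraic setting of Corollary~\ref{C:local}, we classify the actions of general type but do not exclude lineal and focal ones. By \S\ref{SS:elementary}, these can occur only if a subgroup of index at most two has an unbounded quasimorphism.
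\end{remark}

\section{Coarse metric ergodicity for lattices}\label{S:cme}

\subsection{Definitions}

A \emph{Lebesgue $G$-space} is a standard probability space with a Borel action of $G$ preserving the measure class. Let $\Gamma$ be a countable group. A Lebesgue $\Gamma$-space $Z$ is \emph{coarsely metrically ergodic} \cite[Definition 2.3]{BCFS} if the following holds. Whenever $D$ is a Borel metric on a conull Borel subset of $Z$, and $D(\gamma z,\gamma z')=D(z,z')$ for all $\gamma\in\Gamma$ and a.e.\ $(z,z')$, the function $D$ is essentially bounded on $Z\times Z$.

Let $G$ be an lcsc group, let $\mu$ be a symmetric probability measure on $G$ equivalent to Haar measure, and let $(B,\nu)$ be the Poisson boundary of $(G,\mu)$. It is a Lebesgue $G$-space. It comes with a measurable map $b\colon G^{\bbN}\to B$ such that $b_*\mu^{\bbN}=\nu$ and
\[
b(g_1,g_2,\dots)=g_1\,b(g_2,g_3,\dots)\qquad\text{almost surely.}
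\]

\begin{theorem}\label{T:cme}
Let $\Gamma$ be any lattice in $G$. Then $B$ is an amenable $\Gamma$-space, and the diagonal action of $\Gamma$ on $B\times B$ is ergodic and coarsely metrically ergodic.
\end{theorem}

The $G$-space $B$ is amenable by \cite{Zimmer78}, and amenability passes to closed subgroups \cite[Theorem 4.3.5]{Zimmer}. Ergodicity is also known \cite{Kaimanovich}, and we recover it along the way. Put $Z=B\times B$ and $\theta=\nu\otimes\nu$.

\subsection{The bilateral walk on $\Gamma\backslash G$}

Let $(\Omega,\bbP)=(G^{\bbZ},\mu^{\bbZ})$, with the shift $(s\omega)_n=\omega_{n+1}$. Set $w_0=1$ and, for $n\geq1$,
\[
w_n(\omega)=\omega_1\omega_2\cdots\omega_n,\qquad
w_{-n}(\omega)=\omega_0^{-1}\omega_{-1}^{-1}\cdots\omega_{1-n}^{-1}.
\]
Thus $w_n$ depends only on the \emph{future} $(\omega_k)_{k\ge1}$, and $w_{-n}$ only on the \emph{past} $(\omega_k)_{k\le0}$. Since $\mu$ is symmetric, the map
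\[
\zeta\colon\Omega\to Z,\qquad \zeta(\omega)=\big(b(\omega_0^{-1},\omega_{-1}^{-1},\dots),\,b(\omega_1,\omega_2,\dots)\big)
\]
sends $\bbP$ to $\theta$. Almost surely it satisfies
\begin{equation}\label{E:zeta}
\zeta(\omega)=w_n(\omega)\,\zeta(s^n\omega)\qquad(n\in\bbZ).
\end{equation}

Let $m$ be the invariant probability measure on $\Gamma\backslash G$. The invertible transformation $T(\Gamma g,\omega)=(\Gamma g\omega_1,s\omega)$ preserves $m\otimes\bbP$, and
\[
T^n(\Gamma g,\omega)=(\Gamma g\,w_n(\omega),s^n\omega)\qquad(n\in\bbZ).
\]

\begin{lemma}\label{L:ergodic}
The transformation $T$ is ergodic.
\end{lemma}

\begin{proof}
Suppose that $f\in L^2(\Gamma\backslash G)$ satisfies $f(x)=\int f(xg)\,d\mu(g)$. By strict convexity of the norm, $f$ is fixed by $\mu$-a.e.\ $g$. Hence it is fixed by $G$, and so it is constant. By Kakutani's random ergodic theorem \cite{Kakutani}, this implies that the one-sided skew product on $\Gamma\backslash G\times G^{\bbN}$ is ergodic. The transformation $T$ is its natural extension.
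\end{proof}

\subsection{Proof of Theorem~\ref{T:cme}}

Let $A\subset Z$ be a $\Gamma$-invariant Borel set. The function $(\Gamma g,\omega)\mapsto 1_A(g\zeta(\omega))$ is $T$-invariant by \eqref{E:zeta}, hence essentially constant. So $(g\theta)(A)\in\{0,1\}$ for a.e.\ $g$. As $g\theta$ is equivalent to $\theta$, this proves ergodicity.

Now let $D$ be an invariant Borel metric on a conull set $Z_0$. Since $\Gamma$ is countable, we can shrink $Z_0$ so that it is $\Gamma$-invariant and so that, for every $z\in Z_0$ and $\gamma\in\Gamma$, we have $D(\gamma z,\gamma z')=D(z,z')$ for a.e.\ $z'$. For $g\in G$ and $z\in Z_0$ define
\[
r(g,z)=\min\big\{t\in\bbN \;:\; (g\theta)\big(\{z'\in Z_0: D(z,z')\le t\}\big)>1/2\big\}.
\]
This is a finite Borel function, and $r(\gamma g,\gamma z)=r(g,z)$ for $\gamma\in\Gamma$. Two sets of $g\theta$-measure greater than $1/2$ intersect. Therefore
\begin{equation}\label{E:r}
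D(z,z')\le r(g,z)+r(g,z')\qquad\text{for all }g\in G\text{ and }z,z'\in Z_0.
\end{equation}

The formula $R(\Gamma g,\omega)=r(g,g\zeta(\omega))$ defines a finite measurable function almost everywhere on $\Gamma\backslash G\times\Omega$. Choose $t$ such that $\{R\le t\}$ has measure greater than $1/2$. By \eqref{E:zeta},
\[
R\big(T^n(\Gamma g,\omega)\big)=r\big(gw_n(\omega),g\zeta(\omega)\big).
\]
We apply Birkhoff's theorem to $T$ and $T^{-1}$, and then Fubini's theorem. This gives an element $g\in G$ such that, for a.e.\ $\omega$, both sets
\[
I_\pm(\omega)=\big\{n\ge1 \;:\; r\big(gw_{\pm n}(\omega),g\zeta(\omega)\big)\le t\big\}
\]
have density greater than $1/2$ in $\bbN$.

Let $\omega,\omega'$ be independent with law $\bbP$. Let $\omega''$ be the sequence with the past of $\omega$ and the future of $\omega'$. It also has law $\bbP$. So almost surely there exist $n\in I_-(\omega)\cap I_-(\omega'')$ and $n'\in I_+(\omega'')\cap I_+(\omega')$. We have $w_{-n}(\omega)=w_{-n}(\omega'')$ and $w_{n'}(\omega'')=w_{n'}(\omega')$. Hence \eqref{E:r} gives
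\[
D\big(g\zeta(\omega),g\zeta(\omega'')\big)\le2t,\qquad D\big(g\zeta(\omega''),g\zeta(\omega')\big)\le2t.
\]
The pair $(g\zeta(\omega),g\zeta(\omega'))$ has law $g\theta\otimes g\theta$, which is equivalent to $\theta\otimes\theta$. Thus $D\le4t$ almost everywhere. \qed

\section{Boundary maps}\label{S:boundary}

Throughout this section, $\Gamma$ is a lattice in a product $G=G_1\times\dots\times G_N$ of lcsc groups. We write $(x|y)_o$ for the Gromov product, and $\delta$ for a constant such that $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$ for all $o,x,y,z$.

\begin{definition}
An action of $\Gamma$ on $X$ is \emph{$i$-bounded} if $|\cdot|_X$ is bounded on $\Gamma\cap\pr_i^{-1}(U)$ for some identity neighbourhood $U\subset G_i$.
\end{definition}

This property depends only on the equivalence class of the action. The goal of the section is the following.

\begin{prop}\label{P:bounded}
Every action of general type of $\Gamma$ on a separable hyperbolic space $X$ is $i$-bounded for some $i$.
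\end{prop}

We use the case $B_-=B_+$ of \cite[Theorem 3.1]{BCFS}. A \emph{$\Gamma$-map} is a measurable map which is equivariant almost everywhere.

\begin{theorem}[Bader--Caprace--Furman--Sisto]\label{T:BCFS}
Let a countable group $\Gamma$ have an action of general type on a separable hyperbolic space $X$. Let $B$ be an amenable Lebesgue $\Gamma$-space such that $B\times B$ is ergodic and coarsely metrically ergodic. Then there is a $\Gamma$-map $\phi\colon B\to\partial X$ with $\phi(x)\ne\phi(y)$ for a.e.\ $(x,y)$. Every $\Gamma$-map $B\times B\to\partial X$ agrees a.e.\ with $(x,y)\mapsto\phi(x)$ or with $(x,y)\mapsto\phi(y)$.
\end{theorem}

For each $i$, choose a symmetric probability measure $\mu_i$ on $G_i$ equivalent to Haar measure, with Poisson boundary $(B_i,\nu_i)$. The product $(B,\nu)=\prod_i(B_i,\nu_i)$ is the Poisson boundary of $(G,\bigotimes_i\mu_i)$ by \cite[Corollary 3.2]{BS}. By Theorem~\ref{T:cme}, we may apply Theorem~\ref{T:BCFS} to $B$ and to the action in Proposition~\ref{P:bounded}. Let $\phi$ be the resulting map.

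\subsection{The boundary map depends on one coordinate}

The argument here is that of \cite[Claim 4.5]{BCFS}.

\begin{claim}\label{Cl:factor}
There are an index $i$ and a $\Gamma$-map $\phi_i\colon B_i\to\partial X$ such that $\phi(y)=\phi_i(y_i)$ for a.e.\ $y\in B$.
\end{claim}

\begin{proof}
Let $\kappa_i(x,y)\in B$ be obtained from $x$ by substituting $y_i$ for $x_i$. The map $\kappa_i$ is equivariant and sends $\nu\otimes\nu$ to $\nu$. So $\phi(\kappa_i(x,y))$ equals $\phi(x)$ a.e., or it equals $\phi(y)$ a.e. If the first case held for all $i$, then substituting the coordinates one at a time would give $\phi(x)=\phi(y)$ a.e., which is false. Thus the second case holds for some $i$. Fixing a generic $x$ proves the claim.
\end{proof}

\subsection{Small in $G_i$ is bounded in $X$}

We extend the Gromov product to $\partial X$ by taking the infimum of $\liminf(x_m|y_n)_o$ over representing sequences. For any representing sequences, the upper limit exceeds this value by at most $2\delta$.

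\begin{lemma}\label{L:triple}
Suppose that the pairwise Gromov products of $\xi_1,\xi_2,\xi_3\in\partial X$ are at most $R$, both at $o$ and at $o'$. Then $d(o,o')\le2R+6\delta+2$.
\end{lemma}

\begin{proof}
Going far along representing sequences, we find $x_1,x_2,x_3\in X$ whose pairwise products at $o$ and at $o'$ are at most $R'=R+2\delta+1$. By hyperbolicity, at most one $j$ has $(x_j|o')_o>R'+\delta$, and at most one $j$ has $(x_j|o)_{o'}>R'+\delta$. For a remaining index $j$ we get $d(o,o')=(x_j|o')_o+(x_j|o)_{o'}\le2R'+2\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bounded}]
Let $i$ and $\phi_i$ be as in Claim~\ref{Cl:factor}, and fix a visual metric on $\partial X$ based at $o$. Let $E\subset B_i^3$ be the set of triples whose images under $\phi_i$ are pairwise at distance at least $\epsilon$. Almost every triple has distinct images, so we can fix $\epsilon>0$ with $\nu_i^{\otimes3}(E)>1/2$. The images of triples in $E$ have pairwise Gromov products at $o$ bounded by some $R$.

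The action of $G_i$ on $L^\infty(B_i^3)$ is weak* continuous. Hence
\[
U=\{g\in G_i:\nu_i^{\otimes3}(gE)>1/2\}
\]
is an identity neighbourhood. If $\gamma\in\Gamma$ and $\pr_i(\gamma)\in U$, then $E\cap\pr_i(\gamma)E$ has positive measure. By equivariance, the image of a generic triple in this set satisfies the hypothesis of Lemma~\ref{L:triple} with $o'=\gamma o$. So $|\gamma|_X\le2R+6\delta+2$.
\end{proof}

\section{Extending an action to a factor}\label{S:extension}

In this section we prove Theorem~\ref{T:main} and Corollary~\ref{C:comm}.

\subsection{From orbits to spaces}

We call an action of a group $\Gamma$ on a hyperbolic space $X$ \emph{tight} if there is $C$ such that each $x\in X$ satisfies $(ao|bo)_x\le C$ for some $a,b\in\Gamma$. Cobounded actions are tight. So are coarsely minimal ones, because the union of all geodesics between points of $\Gamma o$ is invariant and quasi-convex.

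\begin{lemma}\label{L:rough}
Two tight actions of $\Gamma$ on hyperbolic spaces $X$ and $Y$ with $|\cdot|_X\approx|\cdot|_Y$ are roughly isometric.
\end{lemma}

\begin{proof}
All error terms below depend only on the two actions and on their base points $o$ and $o'$. If $(p|q)_x\le C$, then every point $z$ satisfies
\begin{equation}\label{E:max}
d(z,x)=\max\{d(z,p)-d(x,p),\ d(z,q)-d(x,q)\}+O(1).
\end{equation}
Indeed, the maximum equals $d(z,x)-2\min\{(z|p)_x,(z|q)_x\}$, and this minimum lies in $[0,C+\delta]$.

For $x\in X$ and $y\in Y$, define functions on $\Gamma$ by $u_x(\gamma)=d(x,\gamma o)$ and $u_y(\gamma)=d(y,\gamma o')$. Tightness, \eqref{E:max} and the triangle inequality give
\begin{equation}\label{E:u}
\|u_x-u_{x'}\|_\infty=d(x,x')+O(1),\qquad \|u_y-u_{y'}\|_\infty=d(y,y')+O(1).
\end{equation}
Given $x$, choose $a,b$ with $(ao|bo)_x\le C$. Then $u_x(a)+u_x(b)=d(ao',bo')+O(1)$. So some point $y$ of a geodesic from $ao'$ to $bo'$ has $u_y(a)=u_x(a)+O(1)$ and $u_y(b)=u_x(b)+O(1)$. Apply \eqref{E:max} in $X$ with $z=\gamma o$, and in $Y$ with $z=\gamma o'$. This yields $\|u_x-u_y\|_\infty\le C_1$, with $C_1$ independent of $x$. By symmetry, after enlarging $C_1$, every $y\in Y$ satisfies this inequality for some $x$.

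Hence the closed sets $F(x)=\{y\in Y:\|u_x-u_y\|_\infty\le C_1\}$ are non-empty and cover $Y$, and $F(\gamma x)=\gamma F(x)$. By \eqref{E:u}, we have $d(y,y')=d(x,x')+O(1)$ for all $y\in F(x)$ and $y'\in F(x')$. In particular the sets $F(x)$ have uniformly bounded diameter, and $F$ is the required map.
\end{proof}

\subsection{Construction of a continuous action}

We recall some facts from \cite{Lang}. The \emph{injective hull} $E(Q)$ of a metric space $Q$ is the set of functions $f\colon Q\to\bbR$ such that
\begin{equation}\label{E:extremal}
f(p)=\sup_{q\in Q}\big(d(p,q)-f(q)\big)\qquad(p\in Q),
\end{equation}
with the supremum metric. It contains $Q$ isometrically, with $d(f,p)=f(p)$, and the action of $\Isom(Q)$ extends to it. If $Q$ satisfies the four-point hyperbolicity inequality, then so does $E(Q)$ \cite[Proposition 1.3]{Lang}. Finally, by \cite[Proposition 3.8]{Lang}, there is a choice of constant speed geodesics $\sigma_{xy}\colon[0,1]\to E(Q)$ from $x$ to $y$ which is equivariant under isometries and satisfies
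\begin{equation}\label{E:conical}
d\big(\sigma_{xy}(t),\sigma_{x'y'}(t)\big)\le(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}

\begin{prop}\label{P:extend}
Let $\pi\colon\Gamma\to H$ be a homomorphism with dense image to an lcsc group. Let $\Gamma$ act on a hyperbolic space $X$, and suppose that $|\cdot|_X$ is bounded on $\pi^{-1}(U)$ for some open identity neighbourhood $U\subset H$. Then $H$ acts continuously on a separable hyperbolic space $Y$ such that $|\gamma|_X\approx|\pi(\gamma)|_Y$ and the action of $\Gamma$ on $Y$ is tight.
\end{prop}

\begin{proof}
We first extend the length function. For $h\in H$, let $L(h)$ be the infimum of $\liminf_n|\gamma_n|_X$ over all sequences with $\pi(\gamma_n)\to h$. The function $L$ is lower semicontinuous, symmetric and subadditive, and $L(1)=0$. If $M$ bounds $|\cdot|_X$ on $\pi^{-1}(U)$, then
\[
\big|L(h)-|\gamma|_X\big|\le M\qquad\text{whenever }h\in\pi(\gamma)U.
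\]
The open sets $\pi(\gamma)U$ cover $H$. So $L$ is bounded on compact sets, and $L\circ\pi\approx|\cdot|_X$. Moreover, every point of $H$ is within distance $M$ of $\pi(\Gamma)$ for the left-invariant Borel pseudo-metric $d_0(g,h)=L(g^{-1}h)$. It follows that $d_0$ satisfies the four-point hyperbolicity inequality for some constant.

Next we make this pseudo-metric continuous. Fix a continuous compactly supported function $\varphi\ge0$ on $H$ with integral $1$ for a left Haar measure, and set
\[
f_g(z)=\int_H\varphi(h)\,d_0(gh,z)\,dh,\qquad \rho(g,g')=\sup_{z\in H}|f_g(z)-f_{g'}(z)|.
\]
If $M'$ bounds $L$ on the support of $\varphi$, then $|f_g(z)-d_0(g,z)|\le M'$. Thus $\rho$ is a left-invariant pseudo-metric with $|\rho-d_0|\le2M'$. We also have
\[
f_g(z)-f_1(z)=\int_H\big(\varphi(g^{-1}h)-\varphi(h)\big)\big(d_0(h,z)-d_0(1,z)\big)\,dh.
\]
Therefore $\rho(g,1)\le\int|\varphi(g^{-1}h)-\varphi(h)|\,L(h)\,dh$, which tends to $0$ as $g\to1$.

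Let $Q$ be the metric quotient of $(H,\rho)$, based at the image of $1$. It satisfies the four-point inequality, and $H$ acts on it transitively with continuous orbit maps. In particular $Q$ is separable and the $\Gamma$-orbits are dense in $Q$. Inside $E(Q)$, put
\[
Y_0=Q,\qquad Y_{n+1}=\{\sigma_{xy}(t):x,y\in Y_n,\ t\in[0,1]\},\qquad Y=\bigcup_nY_n.
\]
The space $Y$ is $H$-invariant, geodesic and hyperbolic, and $|\pi(\gamma)|_Y=\rho(1,\pi(\gamma))\approx|\gamma|_X$. By \eqref{E:conical}, equivariance of $\sigma$ and induction, each $Y_n$ is separable and consists of points with continuous orbit maps. An isometric action with continuous orbit maps is continuous. Finally, for $f\in Y$, equation \eqref{E:extremal} provides $p,q\in Q$ with $(p|q)_f<1$. Approximating $p$ and $q$ by points of a $\Gamma$-orbit shows that the action is tight.
\end{proof}

\subsection{Existence of the factor}

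We now take up the setting of Theorem~\ref{T:main}. A lattice in $G$ is a lattice in every closed subgroup containing it \cite[Lemma 1.6]{Raghunathan}. In case (b), the group $\prod_iH_i$ is cocompact in $G$, hence compactly generated. We may therefore assume that $G_i=H_i$ for all $i$.

We will use two facts on quasimorphisms.
\begin{itemize}
\item[(Q1)] A group fixing a point of $\partial X$ has a homogeneous quasimorphism $\beta$ with $|\beta|=\ell_X$, the Busemann quasicharacter; see \cite[\S3]{CCMT} and \cite[\S4]{Manning}.
\item[(Q2)] Let $\Gamma$ be a uniform lattice in a product of compactly generated lcsc groups, with dense projection to each factor. Then every quasimorphism of $\Gamma$ is at bounded distance from the restriction of a continuous quasimorphism of the product. This is due to Burger and Monod \cite[Theorem 16 and Corollary 23]{BMon}, and to Shalom \cite{Shalom} for homomorphisms.
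\end{itemize}
After homogenizing, (Q2) extends each homogeneous quasimorphism of $\Gamma$ to a homogeneous quasimorphism of the product which is bounded on compact sets. Recall also that homogeneous quasimorphisms are conjugation invariant and are additive on commuting elements.

\begin{claim}\label{Cl:exists}
The action is $i$-bounded for some $i$.
\end{claim}

\begin{proof}[Proof in case (a)]
Apply Proposition~\ref{P:extend} to the identity map of the countable discrete group $\Gamma$. We obtain an action on a separable hyperbolic space with the same length function up to $\approx$. Being of general type means that there are loxodromic elements $a,b$ with $\sup_{m,n\in\bbZ}(a^mo|b^no)_o<\infty$, so the new action is again of general type. Now use Proposition~\ref{P:bounded}.
\end{proof}

\begin{proof}[Proof in case (b)]
Let $\beta\neq0$ be the Busemann quasicharacter, extended to $G$ by (Q2). There are an index $i$ and an element $a\in G_i$ with $\beta(a)>0$. Put $G'=\prod_{j\ne i}G_j$.

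Choose a relatively compact set $F\ni1$ of representatives for $\Gamma\backslash G$. Define a $\Gamma$-equivariant map $p\colon G\to X$ by $p(\gamma f)=\gamma o$ for $f\in F$. Since $\Gamma$ is discrete, the subadditive function $c(g)=\sup_{x\in G}d(p(x),p(xg))$ is bounded on compact sets. Since $|\beta|\le|\cdot|_X$ on $\Gamma$, there is a constant $C$ with
\begin{equation}\label{E:beta}
|\beta(x^{-1}y)|\le d(p(x),p(y))+C\qquad(x,y\in G).
\end{equation}
Hence the sequences $q_x=(p(xa^n))_{n\in\bbZ}$ are quasi-geodesics, with constants independent of $x\in G$. Let $\xi_-(x)\neq\xi_+(x)$ be their endpoints.

An element $g\in G'$ commutes with $a$, so $q_x$ and $q_{xg}$ stay within $c(g)$ of each other and have the same endpoints. By the Morse lemma, they are at Hausdorff distance less than a constant $R$ independent of $x$ and $g$. Using \eqref{E:beta}, we find an integer $n=n(x,g)$ with
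\begin{equation}\label{E:n}
d\big(p(xg),p(xa^n)\big)\le R,\qquad|n\beta(a)-\beta(g)|\le R+C.
\end{equation}

Suppose that $\beta(b)>0$ for some $b\in G'$. Then \eqref{E:n} shows that $\xi_\pm(x)=\lim_{k\to\pm\infty}p(xb^k)$. As $b$ commutes with $G_i$, the maps $\xi_\pm$ are right-invariant under $G_i$ as well as under $G'$. So they are constant, and $\Gamma$ fixes two points of $\partial X$. This is impossible for a focal action.

Therefore $\beta$ vanishes on $G'$. By \eqref{E:n}, the integers $n(x,g)$ are uniformly bounded, so $c$ is bounded on $G'$. We conclude from $|\gamma|_X\le c(\pr_i(\gamma))+\sup_{G'}c$.
\end{proof}

\subsection{Uniqueness of the factor}

\begin{claim}\label{Cl:unique}
An action with a loxodromic element is $i$-bounded for at most one $i$.
\end{claim}

\begin{proof}
Suppose that the action is $i$-bounded, and let $Y$ be the $G_i$-space given by Proposition~\ref{P:extend}. Some $g\in G_i$ is loxodromic on $Y$. Let $V$ be any relatively compact open identity neighbourhood in $G$. By Poincar\'e recurrence for the action of $g$ on $\Gamma\backslash G$, there are elements $\gamma_n\in\Gamma\cap Vg^nV^{-1}$ for infinitely many $n\geq 1$. They satisfy $|\gamma_n|_X=|g^n|_Y+O(1)\to\infty$. On the other hand, $\pr_j(\gamma_n)\in\pr_j(VV^{-1})$ for $j\ne i$. As $V$ is arbitrarily small, the action is not $j$-bounded.
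\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Claim~\ref{Cl:exists} and Proposition~\ref{P:extend} provide $i$ and $Y$. Conversely, if a space $Y$ as in the theorem exists for an index $j$, then the action is $j$-bounded by continuity. So $j=i$ by Claim~\ref{Cl:unique}. The last assertion follows from Lemma~\ref{L:rough}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:comm}]
Let $H$ be the Schlichting completion of $(\Lambda,\Gamma)$, that is, the closure of the image of $\Lambda$ in the symmetric group of $\Lambda/\Gamma$. The $\Gamma$-orbits in $\Lambda/\Gamma$ are finite. So $H$ is lcsc, and the stabilizer $U$ of the trivial coset is a compact open subgroup whose preimage in $\Lambda$ is $\Gamma$. Embed $\Lambda$ diagonally in $G\times H$. Then $\Lambda\cap(G\times U)=\Gamma$ is a lattice in $G\times U$, and $\Lambda\cdot(G\times U)=G\times H$. Thus $\Lambda$ is a lattice in $G\times H$ with dense projections. The factor given by Theorem~\ref{T:main} cannot be $H$, since $\Gamma$ would then have bounded orbits.
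\end{proof}

\section{Classification of hyperbolic actions}\label{S:class}

\subsection{Continuous actions of standard groups}

We need some structure theory. A closed group of automorphisms of a tree as in Definition~\ref{D:standard} acts cocompactly, its vertex stabilizers are transitive on spheres, and its open subgroups of finite index are again $2$-transitive on the ends \cite[\S3.1]{BM00a}. For $\bfG$ almost $k$-simple and isotropic, $\bfG(k)^+$ is closed and normal in $\bfG(k)$ and has no proper subgroup of finite index. The quotient $\bfG(k)/\bfG(k)^+$ is compact abelian of finite exponent \cite[\S\S I.1.5, I.2.3]{Margulis}. Standard groups are compactly generated, and their open subgroups of finite index are standard.

For the higher-rank case of the next proposition, compare \cite[\S3]{Haettel}.

\begin{prop}\label{P:standard}
Let $H$ be a standard group.
\begin{itemize}
\item[(i)] If $H$ acts continuously on a hyperbolic space $Y$ with a loxodromic element, then $H$ has rank one and the action is modelled on $X_H$.
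\item[(ii)] A homogeneous quasimorphism of $H$ which is bounded on compact sets is zero.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Rank one.} Choose $a\in H$ translating a geodesic line of $X_H$ by some $\tau>0$. Take the base point $x_0$ on this line, and at a vertex if $X_H$ is a tree. Given $h\in H$, an element of the stabilizer of $x_0$ moves $hx_0$ to the positive half of the line. By properness, there is thus a compact set $C\subset H$ such that each $h$ lies in $Ca^nC$ for some $n\ge0$. For such $n$,
\begin{equation}\label{E:cartan}
|h|_{X_H}=n\tau+O(1),\qquad|h|_Y=|a^n|_Y+O(1).
\end{equation}
If $\ell_Y(a)=0$, then $|h|_Y$ is sublinear in $|h|_{X_H}$ and no element is loxodromic on $Y$. So $a$ is loxodromic on $Y$. The Morse lemma gives a constant $c$ with $|a^{m+n}|_Y\ge|a^m|_Y+|a^n|_Y-c$ for all $m,n\ge0$. Together with subadditivity, this yields
\[
n\,\ell_Y(a)\le|a^n|_Y\le n\,\ell_Y(a)+c.
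\]
By \eqref{E:cartan}, assertion (i) holds with $\lambda=\ell_Y(a)/\tau$. A quasimorphism $\beta$ as in (ii) satisfies $\beta(h)=n\beta(a)+O(1)$ with $n\geq 0$. So it is bounded above or bounded below, and by homogeneity it is zero.

\emph{Higher rank.} Each element of $H$ has a positive power in $\bfG(k)^+$. We may thus assume that $H=\bfG(k)$ with $\bfG$ simply connected, of rank $r\ge2$. Fix a maximal $k$-split torus and an element $\varpi\in k$ with $|\varpi|>1$. Let $A\cong\bbZ^r$ be the group of values at $\varpi$ of the cocharacters of this torus. The normalizer of the torus acts on $A$ through the Weyl group $W$. The representation of $W$ on $A\otimes\bbR$ is irreducible, because $\bfG$ is almost $k$-simple.

The group $H$ acts properly on its symmetric space or building $\Delta$, and $A$ acts as a lattice of translations on a maximal flat. By the Cartan decomposition, $H=CAC$ for a compact set $C$.

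Suppose that $g\in H$ is loxodromic on $Y$, and write $g^m\in Ca_mC$ with $a_m\in A$. Then $|a_m|_\Delta=O(m)$, so the coordinates of $a_m$ in a basis of $A$ are $O(m)$. If no basis element were loxodromic on $Y$, we would get $|g^m|_Y=|a_m|_Y+O(1)=o(m)$. So $A$ contains a loxodromic element, and being abelian it fixes both endpoints of that element. By (Q1), there is a non-zero homomorphism $\beta\colon A\to\bbR$ with $|\beta|=\ell_Y$. Extend $\beta$ linearly to $A\otimes\bbR$. As $\ell_Y$ is conjugation invariant, $|\beta|$ is $W$-invariant. Hence $\ker\beta$ is a $W$-invariant hyperplane. Since $r\ge2$, this contradicts irreducibility, and (i) follows.

A quasimorphism as in (ii) restricts to a $W$-invariant homomorphism on $A$, which must be zero. So it is bounded on $H=CAC$, and hence it is zero.
\end{proof}

\subsection{Ruling out lineal and focal actions}\label{SS:elementary}

Consider the following condition on a group $\Gamma$.
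\begin{itemize}
\item[$(*)$] Every homogeneous quasimorphism on a subgroup of index at most two in $\Gamma$ is zero.
\end{itemize}
By (Q1), under $(*)$ every action with a loxodromic element is of general type. This observation is used in the same way in \cite{Haettel} and \cite[\S4.2]{BCFS}.

\begin{lemma}\label{L:star}
Condition $(*)$ holds for the uniform lattices in Theorem~\ref{T:standard}, and for the lattices in Corollary~\ref{C:local}.
\end{lemma}

\begin{proof}
Let $\Gamma'$ have index at most two in $\Gamma$. In the first case, $\Gamma'$ is a uniform lattice in the product of the closures of its projections. These closures are standard, so we conclude by (Q2) and Proposition~\ref{P:standard}(ii).

The second case is a combination of known results. The irreducible lattice $\Gamma'$ is finitely generated; see \cite[\S IX.3]{Margulis}, and \cite{Raghunathan89} for positive characteristic. So $\Gamma'\cap\prod_i\bfG_i(k_i)^+$ has finite index in $\Gamma'$. Its preimage $\tilde\Gamma$ in the product of the simply connected covers is an irreducible lattice, and it suffices to treat $\tilde\Gamma$. By \cite[Theorem 21]{BMon}, the map $H^2_b(\tilde\Gamma,\bbR)\to H^2(\tilde\Gamma,\bbR)$ is injective. This means that every homogeneous quasimorphism of $\tilde\Gamma$ is a homomorphism. Finally, $\tilde\Gamma$ has finite abelianization by the normal subgroup theorem \cite[Chapter IV]{Margulis}.
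\end{proof}

\subsection{Lattices in products of standard groups}

\begin{proof}[Proof of Theorem~\ref{T:standard}]
By Lemma~\ref{L:star}, the action is of general type under either hypothesis. Theorem~\ref{T:main} gives an index $i$ and a continuous action of $G_i$ on a hyperbolic space $Y$, which has a loxodromic element. By Proposition~\ref{P:standard}, the group $G_i$ has rank one and
\[
|\gamma|_X\approx|\pr_i(\gamma)|_Y\approx\lambda\,|\pr_i(\gamma)|_{X_{G_i}}
\]
for some $\lambda>0$. The index is unique by Theorem~\ref{T:main}. Since $\pr_i(\Gamma)$ is dense in $G_i$, the action of $\Gamma$ on $X_{G_i}$ is cobounded. The last assertion follows from Lemma~\ref{L:rough}, applied to $X$ and to $X_{G_i}$ rescaled by $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:local}]
If $N=1$, then $\Gamma$ is a lattice in an almost simple group of rank $\geq2$ over a local field. By Haettel's theorem \cite{Haettel}, none of its actions has a loxodromic element. If $N\ge2$, then the closure $H_i$ of $\pr_i(\Gamma)$ contains $\bfG_i(k_i)^+$. So it is standard, and in rank one its model space is the symmetric space or Bruhat--Tits tree of $\bfG_i(k_i)$. The action is of general type by Lemma~\ref{L:star}. We conclude by applying Theorem~\ref{T:standard} to $\Gamma<\prod_iH_i$.
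\end{proof}

\subsection{Groups over global fields}

\begin{proof}[Proof of Theorem~\ref{T:global}]
For a set of places $T$, let $G_T$ be the restricted product of the groups $\bfG(K_v)$ over $v\in T$. By reduction theory, $\Gamma$ is a lattice in $G_S$ \cite[\S I.3.2]{Margulis}. By strong approximation, it is dense in $G_T$ whenever $T\subset S$ and $\bfG$ is isotropic at some place of $S\setminus T$ \cite[\S II.6]{Margulis}. The group $\bfG$ is isotropic at all but finitely many places, and $\bfG(K_v)$ is compact at the others.

If $S$ is finite, then $\Gamma$ is an irreducible lattice in the product over the isotropic places of $S$, and Corollary~\ref{C:local} applies.

Suppose that $S$ is infinite. Then $\Gamma$ is dense in each $\bfG(K_v)$ with $v\in S$. It is the directed union of the groups $\bfG(\calO_T)$ for large finite $T\subset S$. These satisfy $(*)$ by Lemma~\ref{L:star}, so $\Gamma$ does too. Hence the action is of general type.

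Choose a loxodromic element $\gamma\in\Gamma$, and a finite set $T\subset S$ containing the archimedean places such that $\gamma\in\bfG(\calO_T)$. Apply Theorem~\ref{T:main} to the finite product
\[
G_S=\Big(\prod_{v\in T}\bfG(K_v)\Big)\times G_{S\setminus T}.
\]
The image of $\gamma$ in $G_{S\setminus T}$ generates a relatively compact subgroup, so it is not loxodromic in any continuous action. The factor given by the theorem is therefore $\bfG(K_v)$ for some $v\in T$. This group is not compact, so it is standard. By Proposition~\ref{P:standard} it has rank one, and the action is modelled on its symmetric space or tree. The place $v$ is unique, since $T$ can be enlarged to contain any two candidates. For coarsely minimal actions, Lemma~\ref{L:rough} again provides the rough homothety.
\end{proof}

\end{document}
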